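\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Observation}[Theorem]{Observation}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\iv}[1]{\llbracket #1\rrbracket}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{sp}

\title{Beyond Pairs of Faces:\\ Strong Limits of Random Permutations Acting on Several Legs}
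\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bifreeness describes the left and right actions of a free product on itself. Its matrix models let the \emph{same} random matrices act by different words on two tensor legs. We determine the strong limit of such models, with any number $k$ of legs, for uniform random permutations and, more generally, for Haar elements of a wreath product $A\wr S_N$ with $A$ compact. The limit is a direct sum of quasi-regular representations of $F_d^{\,k}$, indexed by the ways of gluing legs into blocks. Blocks of size two give bifreeness, which therefore accounts for all outlying eigenvalues of two-faced polynomials. Larger blocks give an $m$-faced form of freeness which no $m-1$ of the faces can detect, and every $m$ occurs. We also obtain the limiting spectrum of finitely many interacting particles on a random regular graph without short cycles. The proof rests on a Haagerup inequality for families of mutually avoiding paths.
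\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

A reduced word has two ends, and operators can act on either of them. Voiculescu's bifree independence \cite{Vo} describes the joint distribution of these two actions on a free product. Its moments are sums over noncrossing bipartitions \cite{CNS,MN}. Diehl, Gerhold and Gilliers \cite{DGG} showed that these sums are half-shuffle exponentials, in a calculus which also contains the biBoolean and type~I bimonotone cases. The axioms of Manzel and Sch\"urmann \cite{MS} allow any number of faces, but in the operator models on free products \cite{GHU} every face acts on one of the same two ends.

Much of the power of freeness comes from random matrices. Since the work of Haagerup and Thorbj{\o}rnsen \cite{HT}, it is known to govern their norms as well as their moments. For pairs of faces one lets random matrices act on $M_N(\CC)$ by left and right multiplication, and bifreeness appears in the limit \cite{Sk}. These moments are taken at a single vector of a space of dimension $N^2$, so they give no upper bound on the spectrum. Two questions arise. Does bifreeness account for \emph{all} outlying eigenvalues? For Haar unitaries, this is the random Akemann--Ostrand conjecture of Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJK}. And when the same matrices act on three or more legs, is the limit still assembled from pairs of faces?

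We answer both questions for random permutations: the first positively, the second negatively. Let $w\mapsto U_w$ be the representation of the free group $\Gamma$ given by independent uniform permutation matrices, restricted to the orthogonal complement of the constants. We prove that, for every $k$, the representation
\[
(g_1,\dots,g_k)\longmapsto U_{g_1}\otimes\dots\otimes U_{g_k}
\]
of $\Gamma^k$ converges strongly to $\bigoplus_\fp\ell^2(\Gamma^k/\Delta_\fp)$. Here $\fp$ ranges over families of disjoint blocks of at least two legs, and $\Delta_\fp$ is the product of the diagonal subgroups of the blocks. If the nonzero matrix entries are replaced by random elements of a compact group, the invariant theory of that group selects the blocks which occur.

The case $k=1$ is the theorem of Bordenave and Collins \cite{BC19}, which extends Friedman's theorem \cite{Fr}. For several legs, two situations were understood. When all legs carry the \emph{same word}, strong convergence was proved in \cite{BC19} for two legs, by Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} for any fixed number, and by Cassidy \cite{Ca} for a growing number. When the legs carry \emph{independent permutations}, it is \cite[Theorem~9.5]{BC23}, a counterpart of the Gaussian result of Belinschi and Capitaine \cite{BeCa}. In both situations the limit is a regular representation, once invariant vectors are removed. To our knowledge, the case of different words in the same permutations was open for every $k\geq2$. There the limit has infinite-dimensional non-tempered parts.

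Several ingredients of the proof come from earlier work. Self-avoiding paths were used to remove exceptional eigenvalues by Massouli\'e \cite{Ma}. Centring in a high trace, and Cauchy--Schwarz over edges used twice, follow \cite{Bo,BC23}. Deducing temperedness from $\ell^2$-bounds goes back to \cite{Ha,CHH} and was brought to strong convergence in \cite{MdlS}. The decomposition into clusters is modelled on the crossed-product approach to the HVZ theorem \cite{GI}. The new point is to keep the length of the paths \emph{fixed} and to make the paths of different legs avoid each other. The resulting operators satisfy a Haagerup inequality on the whole space, and everything that was discarded can be identified exactly.

\subsection{Outline}
\begin{itemize}\itemsep=0pt
\item Section~\ref{sec:model} introduces the limits and the random model. The main results are Theorems~\ref{thm:main} and~\ref{thm:inter}.
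\item Section~\ref{sec:haag} contains the probabilistic estimate, Proposition~\ref{prop:haag}.
\item Section~\ref{sec:limit} decomposes the limit into clusters and proves the main results.
\end{itemize}

\subsection{Conventions}
\begin{enumerate}\itemsep=0pt
\item We write $\iv n=\{1,\dots,n\}$. The standard basis of $\CC^N$ is $(|x\rangle)_{x\in\iv N}$.
\item $\Gamma$ is the free group on $s_1,\dots,s_d$, with $d\geq2$ fixed. Its \emph{letters} are the $s_i^{\pm1}$, and $|w|$ is the length of the reduced word $w$.
\item For unitary representations, $\theta\prec\theta'$ means $\|\theta(a)\|\leq\|\theta'(a)\|$ for all $a$ in the group algebra. The same inequality then holds for matrices over the group algebra. We call $\theta$ \emph{tempered} if $\theta\prec\lambda$, the regular representation.
\end{enumerate}

\section{Many-faced freeness and its matrix models}\label{sec:model}

\subsection{The limits}

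Fix $k\geq1$. We call the elements of $\iv k$ \emph{faces}. As in \cite{DGG}, an \emph{incomplete partition} is a partition of a subset of $\iv k$. The empty partition is allowed.

\begin{Definition}
For a nonempty set $B\subset\iv k$, let $\Delta_B\cong\Gamma$ be the group of all $g\in\Gamma^k$ which are constant on $B$ and equal to $1$ outside $B$. For an incomplete partition $\fp$, put $\Delta_\fp=\prod_{B\in\fp}\Delta_B$, and let $\lambda_\fp$ be the representation of $\Gamma^k$ on $\ell^2(\Gamma^k/\Delta_\fp)$.
\end{Definition}

Thus $\lambda_\varnothing=\lambda$. For $k=2$ and $\fp=\{\{1,2\}\}$, the map $(g,h)\mapsto gh^{-1}$ identifies $\lambda_\fp$ with the left and right actions on $\ell^2(\Gamma)$, the basic example of bifreeness. A single block of size $m$ gives the state $\varphi_m(g_1,\dots,g_m)=\mathbf 1\{g_1=\dots=g_m\}$. Uniqueness of reduced words shows that it obeys the following rule.

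\begin{Observation}[$m$-faced freeness]\label{obs:rule}
For $\alpha\in\iv m$, let $w_\alpha=a_{\alpha,1}\cdots a_{\alpha,n_\alpha}$, where $a_{\alpha,t}\in\CC[\langle s_{i_\alpha(t)}\rangle]$ has no constant term and $i_\alpha(t)\neq i_\alpha(t+1)$. If the $m$ sequences $i_\alpha$ coincide, then
\[
\varphi_m(w_1\otimes\dots\otimes w_m)=\prod_t\varphi_m(a_{1,t}\otimes\dots\otimes a_{m,t}).
\]
Otherwise the left-hand side is zero. On any $m-1$ faces, $\varphi_m$ is the product of the canonical traces.
\end{Observation}

\subsection{The random model}

Let $A$ be a compact metrizable group. The reader may take $A$ trivial throughout. Let $\sigma_1,\dots,\sigma_d$ be uniform permutations of $\iv N$ and let $\zeta_{i,x}$, for $i\in\iv d$ and $x\in\iv N$, be Haar elements of $A$, all independent. We write $w\mapsto\sigma_w$ for the resulting action of $\Gamma$ on $\iv N$. A finite-dimensional unitary representation $V$ of $A$ gives a representation $U^V$ of $\Gamma$ on $\CC^N\otimes V$,
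\[
U^V_{s_i}(|x\rangle\otimes v)=|\sigma_i(x)\rangle\otimes V(\zeta_{i,x})v.
\]
Let $J^V$ be the projection onto $\big(\sum_x|x\rangle\big)\otimes V^A$, where $V^A$ is the space of invariant vectors. Then $U^V_wJ^V=J^VU^V_w=J^V$.

Fix nonzero representations $V_1,\dots,V_k$ and put
\[
\pi_N(g)=U^{V_1}_{g_1}\otimes\dots\otimes U^{V_k}_{g_k},\qquad g\in\Gamma^k.
\]
We denote by $\pi_N^0$ the restriction of $\pi_N$ to $\bigotimes_\alpha\ker J^{V_\alpha}$.

\begin{Definition}
A block $B$ is \emph{neutral} if $V_B:=\bigotimes_{\alpha\in B}V_\alpha$ has a nonzero invariant vector. Let $\cP$ be the set of incomplete partitions all of whose blocks are neutral. Let $\cP^0\subset\cP$ consist of those without singleton blocks.
\end{Definition}

\subsection{Main results}

\begin{Theorem}\label{thm:main}
For every $a\in\CC[\Gamma^k]$, as $N\to\infty$,
\[
\|\pi_N(a)\|\longrightarrow\max_{\fp\in\cP}\|\lambda_\fp(a)\|,\qquad
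\|\pi^0_N(a)\|\longrightarrow\max_{\fp\in\cP^0}\|\lambda_\fp(a)\|
\]
in probability. If $a$ is self-adjoint, the spectra converge in probability, in Hausdorff distance, to the corresponding unions of the sets $\spec\lambda_\fp(a)$.
\end{Theorem}

When only one block is available, we can also count the outliers.

\begin{Corollary}\label{cor:mult}
Suppose that $\cP^0=\{\varnothing,\fp\}$ with $\fp=\{\iv k\}$, and put $r=\dim V_{\iv k}^A$. Let $a$ be self-adjoint. Let $I$ be a compact interval, disjoint from $\spec\lambda(a)$, whose endpoints are not in $\spec\lambda_\fp(a)$. Then the number of eigenvalues of $\pi_N^0(a)$ in $I$ converges in probability to $r\cdot\operatorname{rank}\mathbf 1_I(\lambda_\fp(a))\in\mathbb N\cup\{\infty\}$.
\end{Corollary}

\begin{Example}
Take $A$ trivial and all $V_\alpha=\CC$, so that every block is neutral. For $k=2$, the outliers of a polynomial in left and right multiplications by random permutations, on matrices with zero row and column sums, are those of the bifree model, with the same multiplicities. This is the analogue for permutations of the conjecture in \cite{HJK}. For general $k$, let different faces use disjoint sets of generators. The resulting subgroup acts freely on $\Gamma^k/\Delta_\fp$ for every $\fp\in\cP^0$, and we recover the theorem on independent legs.
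\end{Example}

\begin{Example}
Take $k=m\geq2$, let $A$ be the group of $m$th roots of unity, and let every $V_\alpha$ be its defining character. The only neutral block is $\iv m$. Any $m-1$ faces converge strongly to the regular representation. All $m$ together converge strongly to $\lambda\oplus\lambda_{\{\iv m\}}$, which is not tempered because the nonamenable group $\Delta_{\iv m}$ fixes a vector. So for every $m$ there is a matrix model in which $m$-faced freeness is the only source of outliers.
\end{Example}

One can regard the faces as $k$ particles on the $2d$-regular graph defined by $\sigma_1,\dots,\sigma_d$, and let them interact. Let $\mathcal D$ be the $*$-algebra freely generated by $\CC[\Gamma^k]$ and by projections $D_{\alpha\beta}$, for $\alpha\neq\beta$. We extend the representations to $\mathcal D$ as follows.
\begin{itemize}\itemsep=0pt
\item $\pi_N(D_{\alpha\beta})$ is the projection onto the positions $(x_1,\dots,x_k)$ with $x_\alpha=x_\beta$.
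\item $\lambda_\fp(D_{\alpha\beta})$ is the projection onto the cosets $g\Delta_\fp$ with $g_\alpha=g_\beta$, provided that $\alpha$ and $\beta$ lie in the same block of $\fp$ or both lie in no block. Otherwise it is zero.
\end{itemize}
The \emph{girth} is the least length of a word $w\neq1$ such that $\sigma_w$ has a fixed point. For each $\ell$, the probability that it exceeds $\ell$ has a positive limit \cite{DJPP}.

\begin{Theorem}\label{thm:inter}
For every self-adjoint $H\in\mathcal D$ and every $\eps>0$, there is an $\ell$ such that
\[
\PP\Big(\mathrm{girth}>\ell\ \text{ and }\ d_{\mathrm{Haus}}\Big(\spec\pi_N(H),\bigcup_{\fp\in\cP}\spec\lambda_\fp(H)\Big)>\eps\Big)\longrightarrow0.
\]
\end{Theorem}

\begin{Remark}
The condition on the girth is needed. The operator $\pi_N(D_{12}(s_1,1)D_{12})$ is nonzero whenever $\sigma_1$ has a fixed point, whereas $D_{12}(s_1,1)D_{12}$ vanishes in every $\lambda_\fp$.
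\end{Remark}

\begin{Example}
Take $A$ trivial, $k=2$ and $H=\sum_s\big((s,1)+(1,s)\big)+uD_{12}$, the sum running over all letters. Put $q=2d-1$ and suppose that $u=2(\mu-\mu^{-1})$ with $\mu>\sqrt q$. In the bifree summand $\ell^2(\Gamma)$, the function $w\mapsto\mu^{-|w|}$ is an eigenvector with eigenvalue $2(\mu+q/\mu)$. This number therefore belongs to the limiting spectrum. It describes a bound pair spread over the whole graph. Bound states of two and three particles on random regular graphs are studied numerically in \cite{Va}.
\end{Example}

\section{A Haagerup inequality for mutually avoiding paths}\label{sec:haag}

\subsection{Self-avoiding moves}

Fix representations $W_1,\dots,W_j$ of $A$ and integers $1\leq n_1,\dots,n_j\leq n$. Let $\mathbb S$ be the set of $g\in\Gamma^j$ with $|g_\alpha|=n_\alpha$ for all $\alpha$. For $a\colon\mathbb S\to\CC$, put
\[
T(a)=\sum_{g\in\mathbb S}a(g)\bigotimes_{\alpha=1}^j\big(U^{W_\alpha}_{g_\alpha}-J^{W_\alpha}\big).
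\]
For $w\neq1$, the matrix $U_w-J$ is the product of the matrices $U_s-J$ over the letters $s$ of $w$. Expanding these products in the basis $(|x\rangle)$ writes $T(a)$ as a sum over the following objects.

\begin{Definition}
A \emph{move} consists of an element $g\in\mathbb S$ and, for each $\alpha$, a \emph{path} $x_{\alpha,0},\dots,x_{\alpha,n_\alpha}$ in $\iv N$. The steps of this path read the letters of $g_\alpha$ from right to left. The move is \emph{self-avoiding} if all the points $x_{\alpha,r}$, for all $\alpha$ and $r$ together, are distinct. We denote by $T^\sharp(a)$ the part of $T(a)$ coming from self-avoiding moves.
\end{Definition}

\begin{Proposition}\label{prop:haag}
For every $\eps>0$ there is a constant $C(d,j,\eps)$, independent of $n$ and $a$, such that
\[
\PP\big(\|T^\sharp(a)\|>C(d,j,\eps)\,n^{2j}\mathrm e^{\eps n}\|a\|_2\big)\longrightarrow0\qquad\text{as }N\to\infty.
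\]
\end{Proposition}

The operator $T^\sharp(a)$ splits along the irreducible summands of the $W_\alpha$. We may therefore assume that each $W_\alpha$ is irreducible, and also that $\|a\|_2=1$. Put
\[
p=\Big\lceil\frac{j\log N}{2\eps n}\Big\rceil,\qquad L=2p\sum_\alpha n_\alpha.
\]
Throughout the proof $N$ is large, so that $L\leq2j^2\eps^{-1}\log N$. The letter $C$ denotes constants depending only on $d$, $j$ and $\eps$.

\subsection{The weight of a configuration}

A \emph{configuration} is a sequence of $2p$ self-avoiding moves, with words $g^1,\dots,g^{2p}$, such that the paths of each face concatenate to a closed walk. It has $L$ steps in total. The starting points of the $j$ walks are the \emph{base points}. The endpoints of the paths are the \emph{junctions}, and there are at most $2pj$ of them.

A step from $x$ to $y$ \emph{uses} the edge $(x,i,y)$ if it reads $s_i$, and the edge $(y,i,x)$ if it reads $s_i^{-1}$. The edges used form a graph $G$ with at most $j$ components. We write $\mathsf v$, $\mathsf e$ and $b$ for its number of vertices, number of edges and cycle rank, so that $\mathsf v-\mathsf e\leq j-b$. Let $m_e$ be the number of steps using the edge $e$. Self-avoidance implies that \emph{no move uses an edge twice}.

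For $e=(x,i,y)$, put $S_e=\mathbf 1\{\sigma_i(x)=y\}$. A step of the face $\alpha$ along $e$ contributes the factor $S_e-1/N$ if $W_\alpha$ is trivial, and $S_eW_\alpha(\zeta_{i,x})^{\pm1}$ otherwise. Multiply these factors along each walk, take traces and multiply over the faces. The expectation of the result is the \emph{weight} $\omega(\gamma)$ of the configuration $\gamma$. Since $T^\sharp(a)^*=T^\sharp(a^*)$ with $a^*(g)=\overline{a(g^{-1})}$, we have
\begin{equation}\label{eq:trace}
\EE\Tr\big(T^\sharp(a)^*T^\sharp(a)\big)^p=\sum_\gamma\omega(\gamma)\prod_{t=1}^{2p}a_t(g^t),
\end{equation}
where $a_t$ is alternately $a$ and $a^*$.

\begin{Definition}
Two distinct edges \emph{conflict} if they have the same label $i$ and either the same source or the same target. An edge $e$ is \emph{light} if $m_e=1$ and both its endpoints have degree two in $G$ and are not junctions. We denote by $u$ the number of light edges.
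\end{Definition}

A light edge conflicts with no other edge. Indeed, at each of its endpoints the path which uses it continues along the only other edge present. A conflict would make the word of this path non-reduced.

\begin{Lemma}\label{lem:weight}
There is a constant $C_0$, depending only on $d$ and on the dimensions of the $W_\alpha$, such that
\[
|\omega(\gamma)|\leq C_0\sum_FN^{-\mathsf e-h-u/3}.
\]
Here $F$ runs over the conflict-free sets of non-light edges, and $h=h(F)=\sum_{e\notin F}(m_e-1)$.
\end{Lemma}

\begin{proof}
The traces involving the $\zeta_{i,x}$ are independent of the permutations, and their product is bounded by $\prod_\alpha\dim W_\alpha$. Suppose that a light edge $(x,i,y)$ is used by a face with $W_\alpha$ nontrivial. Then $\zeta_{i,x}$ occurs exactly once, and $\omega(\gamma)=0$. We may thus assume that every light edge contributes $S_e-1/N$.

For a non-light edge, the product of its $m_e$ scalar factors equals $\tau_eS_e+\tau_e'$, with constants $|\tau'_e|\leq N^{-m_e}$ and $|\tau_e|\leq1+1/N$. Expand the product, and let $F$ be the set of edges for which $\tau_eS_e$ is chosen. The term vanishes unless $F$ is conflict-free. Moreover $\prod_{e\in F}|\tau_e|\leq2$.

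Fix a label $i$, and suppose that it is carried by $r$ edges of $F$ and by $u'$ light edges. These edges are conflict-free. Any $m$ of them are therefore all present with probability $(N-m)!/N!=\EE\,Y^{-m}$, where $Y$ has the Gamma distribution with shape $N+1$. Hence the label $i$ contributes
\[
\EE\Big[Y^{-r}\Big(\frac1Y-\frac1N\Big)^{u'}\Big]=N^{-r-u'}\,\EE\Big[\Big(\frac NY\Big)^{r+u'}\Big(1-\frac YN\Big)^{u'}\Big].
\]
We have $\EE(N/Y)^{2(r+u')}\leq(1-2L/N)^{-2L}\leq2$. Also
\[
\EE\exp\big(\pm(Y-N)/\sqrt N\big)=\mathrm e^{\mp\sqrt N}\big(1\mp N^{-1/2}\big)^{-N-1}\leq2,
\]
which gives $\EE|1-Y/N|^{2u'}\leq4(2u')!\,N^{-u'}\leq4N^{-2u'/3}$. By Cauchy--Schwarz, the label $i$ contributes at most $3N^{-r-u'-u'/3}$ in absolute value. It remains to multiply over the labels and by the factors $N^{-m_e}=N^{-1-(m_e-1)}$ of the non-light edges outside $F$.
\end{proof}

\subsection{Counting patterns}

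A \emph{pattern} is a pair $(\gamma,F)$ as in Lemma~\ref{lem:weight}, taken up to permutations of $\iv N$. Its \emph{defect} is $\kappa=b+h+u$. A pattern has at most $N^{\mathsf v}$ representatives, so \eqref{eq:trace} gives
\begin{equation}\label{eq:patterns}
\EE\|T^\sharp(a)\|^{2p}\leq C_0N^j\sum_{\text{patterns}}N^{-\kappa/3}\prod_t|a_t(g^t)|.
\end{equation}

\begin{Lemma}\label{lem:large}
There is an integer $K=K(d,j,\eps)$ such that the patterns with $\kappa>K$ contribute $o(1)$ to the right-hand side of \eqref{eq:patterns}.
\end{Lemma}

\begin{proof}
Run through the walks one after another, numbering the vertices in order of appearance. There are at most $L$ vertices. Record the numbers of the $j$ base points. For each step, record its letter, whether its edge is in $F$, and which of the following cases holds:
\begin{enumerate}\itemsep=0pt
\item[(i)] it leads to a new vertex;
\item[(ii)] it uses an edge of $F$ which was used before;
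\item[(iii)] neither of these.
\end{enumerate}
In case (ii) the edge is determined by the letter, because $F$ is conflict-free. In case (iii) we also record the endpoint. This record determines the pattern.

At most $\mathsf e-\mathsf v+j\leq b+j$ steps use a new edge leading to an old vertex. Exactly $h$ steps repeat an edge outside $F$. So case (iii) occurs at most $\kappa+j$ times, and there are at most $(12d)^LL^{\kappa+2j}$ patterns of defect $\kappa$. As $|a_t|\leq1$, the contribution in question is at most
\[
C_0N^j(12d)^LL^{2j}\sum_{\kappa>K}\big(LN^{-1/3}\big)^\kappa.
\]
This tends to zero as soon as $K/3>j+2j^2\eps^{-1}\log(12d)$.
\end{proof}

It is essential that $K$ does not depend on $n$. For the remaining patterns we use a special case of Finner's inequality \cite{Fi}. Let $f_t\geq0$ be functions of some of the variables $z_1,\dots,z_m$, which range over finite sets. If each variable occurs in at least two of the $f_t$, then
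\begin{equation}\label{eq:finner}
\sum_{z_1,\dots,z_m}\prod_tf_t\leq\prod_t\|f_t\|_2,
\end{equation}
where each norm is taken over the variables of $f_t$. To prove this, sum out one variable at a time. Apply Cauchy--Schwarz to two of the factors containing it, and bound the other factors containing it by their $\ell^2$-norms in that variable.

\begin{Lemma}\label{lem:small}
The sum of $\prod_t|a_t(g^t)|$ over the patterns with $\kappa\leq K$ is at most $L^C(Cn^{2j})^{2p}$.
\end{Lemma}

\begin{proof}
\emph{Edges used once.} Every vertex of degree one in $G$ is a junction. Since $\sum_x(\deg x-2)=2(\mathsf e-\mathsf v)\leq2K$, we obtain
\[
\sum_{\deg x\geq3}\deg x\leq3\sum_{\deg x\geq3}(\deg x-2)\leq6K+6pj.
\]
A non-light edge with $m_e=1$ meets either a vertex of degree at least three or a junction of degree at most two. Together with the $u\leq K$ light edges, this leaves at most
\[
M:=7K+10pj
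\]
edges with $m_e=1$.

\emph{The core.} Call a vertex \emph{protected} if it is a base point or an endpoint of an edge $e\notin F$ with $m_e\geq2$. There are at most $j+2K$ protected vertices. Repeatedly delete unprotected vertices of degree one, with their edges, and call the result the \emph{core} $G_0$. Then $G$ consists of $G_0$ and of trees hanging from it. A hanging edge is a bridge, so closed walks use it an even number of times. It therefore belongs to $F$. In particular, no two hanging edges conflict.

The core has cycle rank at most $K$, each of its components contains a base point, and its leaves are protected. It is thus a subdivision of a multigraph with at most $C$ vertices and edges, among whose vertices are the base points. This has two consequences. First, there are at most $L^C$ possibilities for $G_0$ as an unlabelled multigraph with base points. Second, $G_0$ has at most $C$ self-avoiding paths with a given start and a given length, because such a path passes each branch vertex at most once.

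\emph{Shapes.} A self-avoiding path in $G$ first descends towards the core, then runs inside the core, and finally ascends away from it. Any of the three parts may be empty. Its \emph{itinerary} consists of the number of descending steps, the path in the core, and the number of ascending steps. The vertex of the core at or above which the path starts is known from the earlier itineraries of the same face. So there are at most $Cn^2$ choices for each itinerary. A \emph{shape} consists of the unlabelled core with its base points and of all $2pj$ itineraries. There are at most $L^C(Cn^2)^{2pj}$ shapes.

\emph{Summation over letters.} Fix a shape which comes from a pattern with $\kappa\leq K$. Orient the edges of the core arbitrarily. Introduce one variable for each edge of the core, namely the letter read along its orientation. Introduce also one variable for each ascending \emph{step}, namely the letter it reads. A descending step undoes the most recent ascending step of the same face which has not yet been undone, and reads the inverse letter. This matching depends only on the shape. Every ascending step is undone, since the walks are closed, and this happens in a later move.

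Consequently, every letter of every $g^t$ is a prescribed variable or its inverse. No variable occurs twice in the same move. All variables but at most $M$ occur in at least two moves.

The shape and the values of the variables determine $\gamma$ up to permutations of $\iv N$. Indeed, hanging edges do not conflict, so two ascending steps from the same vertex use the same edge exactly when they read the same letter. The set $F$ contains all but at most $K$ of the edges with $m_e\geq2$. So there are at most $(L+1)^K2^M$ choices for $F$.

Regard $a_t$ as a function of tuples of letters, equal to zero on non-reduced words. Fix the variables which occur only once, in at most $(2d)^M$ ways. By \eqref{eq:finner}, the sum of $\prod_t|a_t(g^t)|$ over the other variables is at most $1$. Altogether the sum in the lemma is at most
\[
L^C(Cn^2)^{2pj}(L+1)^K(4d)^{7K+10pj},
\]
which has the required form.
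\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:haag}]
By the choice of $p$, we have $N^j\leq\mathrm e^{2p\eps n}$. Hence \eqref{eq:patterns} and the two lemmas give
\[
\EE\|T^\sharp(a)\|^{2p}\leq2C_0L^C\big(Cn^{2j}\mathrm e^{\eps n}\big)^{2p}.
\]
By Markov's inequality, $\|T^\sharp(a)\|$ exceeds $2Cn^{2j}\mathrm e^{\eps n}$ with probability at most $2C_0L^C4^{-p}$. This tends to zero, because $p$ and $L$ are both of order $\log N$.
\end{proof}

\subsection{Removing the self-avoidance}

Let $c_n$ be the number of points of $\iv N$ fixed by some $\sigma_w$ with $1\leq|w|\leq n$. Call $(x_1,\dots,x_j)$ \emph{$n$-generic} if the points $\sigma_wx_\alpha$, for $|w|\leq n$ and $\alpha\in\iv j$, are all distinct. Let $\chi_n$ be the projection onto the $n$-generic positions.

\begin{Lemma}\label{lem:compare}
For every realization, $\|(T(a)-T^\sharp(a))\chi_n\|\leq C_a\sqrt{(c_n+1)/N}$, where $C_a$ depends only on $a$.
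\end{Lemma}

\begin{proof}
Fix $g\in\mathbb S$, and expand each factor $U_s-J$ into its two terms. A term of the expansion corresponds to a random move. This move follows the permutation at each step where $U_s$ was chosen, and jumps to an independent uniform point at each step where $J$ was chosen. Restrict the term to the moves which are not self-avoiding. Its block from the position $x$ to the position $y$ then has norm at most $P(x,y)$, the probability that the random move started at $x$ ends at $y$ and is not self-avoiding.

The unrestricted transition kernel is doubly stochastic, so $\sum_xP(x,y)\leq1$. Now let $x$ be $n$-generic, and cut the paths into segments at the jumps. There is no coincidence among the initial segments. A point of a later segment coincides with a given point of another segment with probability $1/N$. It coincides with a given other point of its own segment with probability at most $c_n/N$. Thus $\sum_yP(x,y)\leq j^2(n+1)^2(c_n+1)/N$, and Schur's test finishes the proof.
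\end{proof}

\section{Decomposition of the limit}\label{sec:limit}

\subsection{Good sequences}

Consider the following countably many events.
\begin{enumerate}\itemsep=0pt
\item[(G1)] For each $n$, the event $c_n\leq\sqrt N$.
\item[(G2)] For each pair of noncommuting words $w$, $w'$, the event that $\sigma_w$ and $\sigma_{w'}$ have no common fixed point.
\item[(G3)] The event $\|T^\sharp(a)\|\leq C(d,j,\eps)n^{2j}\mathrm e^{\eps n}\|a\|_2$, for each choice of $W_\alpha=V_{B_\alpha}$ with disjoint blocks $B_1,\dots,B_j$, of the lengths, of a rational $\eps>0$, and of $a$ with values in $\mathbb Q+\mathrm i\mathbb Q$.
\end{enumerate}
Each of them has probability tending to one. For (G3) this is Proposition~\ref{prop:haag}. For the other two, note that $m$ given edges are present with probability $O(N^{-m})$. A fixed point of $\sigma_w$, with $w\neq1$, lies in a connected subgraph of bounded size which is not a tree. The expected number of these is $O(1)$. A common fixed point as in (G2) lies in a connected subgraph of bounded size with more edges than vertices. The expected number of those is $O(1/N)$.

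A sequence of realizations, with $N\to\infty$, is \emph{good} if it eventually belongs to each of these events. If one of our convergence statements failed, a diagonal choice would produce a good sequence along which it fails by a fixed amount. In the case of Theorem~\ref{thm:inter}, this sequence could be chosen with girth tending to infinity.

We therefore fix a good sequence and a free ultrafilter. Let $\cH$ be the ultraproduct of the Hilbert spaces of the $\pi_N$, and let $\Pi$ be the resulting representation of $\mathcal D$. Then $\|\Pi(H)\|$ is the limit of $\|\pi_N(H)\|$ along the ultrafilter. For self-adjoint $H$, the spectrum of $\Pi(H)$ is the Hausdorff limit of the spectra.

\subsection{Types and clusters}

\begin{Definition}
The \emph{type} of $x\in\iv N^k$ is the equivalence relation on $\Gamma\times\iv k$ defined by
\[
(w,\alpha)\sim(w',\beta)\iff\sigma_wx_\alpha=\sigma_{w'}x_\beta.
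\]
Let $\mathcal X$ be the compact space of all left-invariant equivalence relations on $\Gamma\times\iv k$, with the product topology. Its points are also called types.
\end{Definition}

A type is the same as a $\Gamma$-set with marked points $y_1,\dots,y_k$ which meet every orbit, up to isomorphism. The group $\Gamma^k$ acts on $\mathcal X$ by moving $y_\alpha$ to $g_\alpha y_\alpha$. A continuous function on $\mathcal X$ acts on each $\bigotimes_\alpha(\CC^N\otimes V_\alpha)$, and hence on $\cH$, by multiplication by its value at the type of the position. This representation of $C(\mathcal X)$ has a spectral measure $\mathsf E$, and $\Pi(g)\mathsf E(Z)\Pi(g)^*=\mathsf E(gZ)$ for every Borel set $Z$.

For noncommuting $w$ and $w'$, the types in which both fix $y_\alpha$ form a clopen set. By (G2), $\mathsf E$ vanishes on it. So $\mathsf E$ is concentrated on the types whose stabilizers are abelian, and therefore cyclic. There are only countably many such types. Hence
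\[
\cH=\bigoplus_\rho\cH_\rho,\qquad\cH_\rho=\mathsf E(\{\rho\})\cH,\qquad\Pi(g)\cH_\rho=\cH_{g\rho}.
\]

In each $\Gamma^k$-orbit of such types, choose one representative $\rho$ in which marked points lying in the same $\Gamma$-orbit coincide. It is described by a partition $\fq$ of $\iv k$ into \emph{clusters}, together with the cyclic stabilizer $C_B$ of the point of each cluster $B$. Let $\ft\subset\fq$ consist of the clusters with $C_B=\{1\}$.

An element $g$ fixes $\rho$ if and only if, for every $B\in\fq$, the elements $g_\alpha$ with $\alpha\in B$ normalize $C_B$ and lie in a single coset of $C_B$. The normalizer of a nontrivial cyclic subgroup of $\Gamma$ is cyclic. So the stabilizer of $\rho$ is
\[
G_\rho=\Delta_\ft\times M_\rho,
\]
where $M_\rho$ is abelian and involves only the faces in the clusters of $\fq\setminus\ft$.

For a block $B$, we identify $\operatorname{span}\{|x\rangle^{\otimes B}\}\otimes V_B$ with $\CC^N\otimes V_B$. The group $\Delta_B$ acts on this subspace by $U^{V_B}$. Put $\xi_B=N^{-1/2}\sum_x|x\rangle^{\otimes B}$, and let $J_B$ be the projection onto $\xi_B\otimes V_B^A$, acting on the legs in $B$. On the subspace just described, $J_B$ is $J^{V_B}$. It vanishes unless $B$ is neutral. We use the same symbol for the induced projection on $\cH$.

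\begin{Lemma}\label{lem:J}
For $B\in\ft$, the projection $J_B$ leaves $\cH_\rho$ invariant and commutes with $\Pi(G_\rho)$.
\end{Lemma}

\begin{proof}
The commutation is clear. Let $D$ be the projection onto the positions with $\sigma_wx_\alpha=\sigma_{w'}x_\beta$. A vector lies in $\cH_\rho$ exactly when every such $D$ acts on it by the scalar $0$ or $1$ prescribed by $\rho$.

If $\alpha,\beta\notin B$, then $D$ commutes with $J_B$. If $\alpha,\beta\in B$ and $w=w'$, then $\rho$ prescribes $1$ and $DJ_B=J_B$. In the remaining cases $\rho$ prescribes $0$. At finite $N$ we then have $\|DJ_B\|^2\leq(c_{|w|+|w'|}+1)/N$, so $DJ_B=0$ on $\cH$ by (G1).
\end{proof}

The projections $J_B$, for $B\in\ft$, commute with each other. For $\fp\subset\ft$, let $\cH_{\rho,\fp}$ be the subspace of $\cH_\rho$ on which $J_B=1$ for $B\in\fp$ and $J_B=0$ for $B\in\ft\setminus\fp$. It is zero unless $\fp\in\cP$. We obtain a decomposition into $\mathcal D$-invariant subspaces,
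\begin{equation}\label{eq:decomp}
\cH=\bigoplus_{\rho,\,\fp}\cH^{\rho,\fp},\qquad\cH^{\rho,\fp}=\bigoplus_{g\in\Gamma^k/G_\rho}\Pi(g)\cH_{\rho,\fp},
\end{equation}
where $\rho$ now runs over the chosen representatives.

\begin{Proposition}\label{prop:tempered}
The representation of $G_\rho$ on $\cH_{\rho,\fp}$ is weakly contained in $\ell^2(G_\rho/\Delta_\fp)$.
\end{Proposition}

\begin{proof}
Call this representation $\theta$. The subgroup $\Delta_\fp$ acts trivially. We claim that $\Delta_{\ft\setminus\fp}$ acts by a tempered representation.

Choose distinct $B_1,\dots,B_j\in\ft\setminus\fp$, and take $W_\alpha=V_{B_\alpha}$ in Section~\ref{sec:haag}. Regard $a\colon\mathbb S\to\CC$ as an element of the group algebra of $\Delta_{B_1}\times\dots\times\Delta_{B_j}$. A vector $\psi\in\cH_{\rho,\fp}$ is supported on positions which are constant on each $B_\alpha$ and for which the resulting $j$-tuple is $n$-generic. It is also killed by every $J_{B_\alpha}$. By Lemma~\ref{lem:compare} and (G1), we therefore have, in $\cH$,
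\[
\theta(a)\psi=T(a)\chi_n\psi=T^\sharp(a)\psi.
\]
By (G3), and by density of the rational functions $a$, it follows that $\|\theta(a)\|\leq C(d,j,\eps)n^{2j}\mathrm e^{\eps n}\|a\|_2$.

Now let $a\in\CC[\Delta_{\ft\setminus\fp}]$ involve only words of length at most $n$ in each coordinate. Split it according to the lengths of the coordinates into at most $(n+1)^k$ pieces. In each piece, discard the coordinates of length zero. As $\|a\|_2\leq\|\lambda(a)\|$, we obtain
\[
\|\theta(a)\|\leq C'(n+1)^{3k}\mathrm e^{\eps n}\|\lambda(a)\|,
\]
with $C'$ independent of $n$ and $a$. Apply this to $(a^*a)^m$, take $2m$th roots and let $m\to\infty$. This gives $\|\theta(a)\|\leq\mathrm e^{\eps n}\|\lambda(a)\|$. Letting $\eps\to0$ proves the claim.

Finally, $C^*(M_\rho)=C_r^*(M_\rho)$ is commutative, hence nuclear. The commuting representations of $\Delta_{\ft\setminus\fp}$ and $M_\rho$ thus combine to a tempered representation of $\Delta_{\ft\setminus\fp}\times M_\rho\cong G_\rho/\Delta_\fp$.
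\end{proof}

\subsection{Proofs of the main results}

\begin{Proposition}[upper bound]\label{prop:upper}
The restriction of $\Pi(a)$ to $\cH^{\rho,\fp}$ has norm at most $\|\lambda_\fp(a)\|$ for every $a\in\CC[\Gamma^k]$. If $\ft=\fq$, the same holds for every $a\in\mathcal D$.
\end{Proposition}

\begin{proof}
Each $D_{\alpha\beta}$ acts on $\Pi(g)\cH_{\rho,\fp}\subset\cH_{g\rho}$ by a scalar depending only on $g\rho$. Fix representatives of $\Gamma^k/G_\rho$. An element $a\in\mathcal D$ then acts on $\cH^{\rho,\fp}$ by a matrix with entries $\theta(a_{g,g'})$, where the elements $a_{g,g'}\in\CC[G_\rho]$ do not depend on $\theta$. The norm of this matrix is the supremum of the norms of its finite corners. By Proposition~\ref{prop:tempered}, it can only increase when $\theta$ is replaced by $\ell^2(G_\rho/\Delta_\fp)$. This replacement produces a representation $\lambda'$ of $\mathcal D$ on $\ell^2(\Gamma^k/\Delta_\fp)$ which equals $\lambda_\fp$ on $\Gamma^k$. The first assertion follows.

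Suppose that $\ft=\fq$. Then $\lambda'(D_{\alpha\beta})$ is the indicator of $g_\alpha=g_\beta$ if $\alpha$ and $\beta$ lie in the same cluster of $\fq$, and is zero otherwise. Multiply the coordinates in each cluster $B\in\fq\setminus\fp$ on the right by an element $h_B\in\Gamma$. This unitary map commutes with $\Gamma^k$. On any given finite set of cosets it intertwines $\lambda'(D_{\alpha\beta})$ with $\lambda_\fp(D_{\alpha\beta})$, provided that the words $h_Bh_{B'}^{-1}$, for $B\neq B'$, are long enough. Testing on finitely supported vectors gives $\|\lambda'(a)\|\leq\|\lambda_\fp(a)\|$.
\end{proof}

Let $\cH^0=\bigcap_\alpha\ker J_{\{\alpha\}}$. This is the ultraproduct of the spaces of the $\pi_N^0$.

\begin{Proposition}[lower bound]\label{prop:lower}
For $\fp\in\cP$, the representation $\Pi$ of $\mathcal D$ contains $\lambda_\fp$. If $\fp\in\cP^0$, this copy can be chosen inside $\cH^0$.
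\end{Proposition}

\begin{proof}
By (G1), there are points $x=x_N$ such that, for each $w\neq1$, we eventually have $\sigma_wx\neq x$. Let $R$ be the set of faces not covered by $\fp$. Choose unit vectors $v_B\in V_B^A$ for $B\in\fp$, and $v_\alpha\in V_\alpha$ for $\alpha\in R$. Put
\begin{equation}\label{eq:xi}
\xi=\bigotimes_{B\in\fp}(\xi_B\otimes v_B)\otimes\bigotimes_{\alpha\in R}(|x\rangle\otimes v_\alpha).
\end{equation}
This vector is fixed by $\Delta_\fp$. In it, the positions of the blocks of $\fp$ are independent and uniform. By (G1), it therefore lies in $\cH_\rho$, where $\rho$ has trivial stabilizers and its clusters are the blocks of $\fp$ and, if it is nonempty, $R$.

If $g\notin G_\rho$, then $\Pi(g)\xi$ has another type and is orthogonal to $\xi$. If $g\in G_\rho\setminus\Delta_\fp$, then $g$ moves $x$, and again $\Pi(g)\xi\perp\xi$. So the vectors $\Pi(g)\xi$, for $g\in\Gamma^k/\Delta_\fp$, are orthonormal. Their types show that the $D_{\alpha\beta}$ act on them as in $\lambda_\fp$.

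If $\fp$ has no singleton block, then $\|J_{\{\alpha\}}\xi\|\leq N^{-1/2}$ at finite $N$, for every $\alpha$. Hence $\xi\in\cH^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The decomposition \eqref{eq:decomp} and the two propositions give
\[
\|\Pi(a)\|=\max_{\fp\in\cP}\|\lambda_\fp(a)\|.
\]
The projection $J_{\{\alpha\}}$ commutes with $\Pi(\Gamma^k)$. If $\{\alpha\}\in\fp$, it is therefore the identity on $\cH^{\rho,\fp}$. Consequently
\begin{equation}\label{eq:centred}
\cH^0\subset\bigoplus_\rho\bigoplus_{\fp\in\cP^0}\cH^{\rho,\fp},
\end{equation}
and the norm of $\Pi(a)$ on $\cH^0$ is $\max_{\fp\in\cP^0}\|\lambda_\fp(a)\|$. These equalities hold for all $a$, so the generated $C^*$-algebras are isomorphic and the spectra agree. The good sequence and the ultrafilter were arbitrary, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mult}]
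The partition $\fp=\{\iv k\}$ occurs in \eqref{eq:decomp} for only one representative $\rho$. The space $\cH_{\rho,\fp}$ is the $r$-dimensional space $\xi_{\iv k}\otimes V_{\iv k}^A$ spanned by the vectors \eqref{eq:xi}. Hence $\cH^{\rho,\fp}$ is a sum of $r$ copies of $\lambda_\fp$, contained in $\cH^0$. By \eqref{eq:centred} and Proposition~\ref{prop:upper}, its orthogonal complement in $\cH^0$ is tempered.

The function $\mathbf 1_I$ is continuous near the limiting spectrum. The ultraproduct of the projections $\mathbf 1_I(\pi_N^0(a))$ is therefore the spectral projection of $\Pi(a)|_{\cH^0}$ for $I$. Its rank is $r\cdot\operatorname{rank}\mathbf 1_I(\lambda_\fp(a))$. Finally, the rank of an ultraproduct of projections is the limit of their ranks in $\mathbb N\cup\{\infty\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inter}]
Take a good sequence whose girth tends to infinity. Then $\mathsf E$ is concentrated on types with trivial stabilizers, so $\ft=\fq$ in every nonzero summand of \eqref{eq:decomp}. Propositions~\ref{prop:upper} and~\ref{prop:lower} give $\|\Pi(H)\|=\max_{\fp\in\cP}\|\lambda_\fp(H)\|$ for all $H\in\mathcal D$. Equality of the spectra follows as before.
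\end{proof}

\section{Conclusion and perspectives}

\subsection{Summary}

For random permutations, and for their extensions by a compact group, we found the complete spectral limit when the same matrices act on several legs.
\begin{enumerate}\itemsep=0pt
\item Faces which stay far from each other, and carry no invariant vector, behave as in the regular representation.
\item Every other contribution comes from neutral clusters spread uniformly over the graph. A cluster of two faces is bifree, and a cluster of $m$ faces is $m$-faced free.
\item Short cycles do not affect the spectra of elements of $\CC[\Gamma^k]$, because they give amenable stabilizers. They can affect interacting particles.
\end{enumerate}

\subsection{Outlook}

The number of faces is fixed in this work, and the passage to an ultraproduct gives no rate of convergence. The argument also uses the sparsity of permutation matrices throughout, so it does not cover Haar unitaries.

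On the algebraic side, Observation~\ref{obs:rule} extends the bifree rule for commuting faces to any number of faces. We have not shown that it comes from a universal product in the sense of \cite{MS}. It would be interesting to find the largest class of states on which it defines a positive product, and to see whether its cumulants admit a half-shuffle description like that of \cite{DGG}.

\end{document}
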